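\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb{R}}
\def\eps{\varepsilon}
\def\E{\mathcal{E}}
\def\B{\mathcal{B}}
\def\I{\mathcal{I}}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\Wp{\dot W^{1,p}}

\title[Optimal extinction rates]{Optimal extinction rates for the Sobolev-critical doubly nonlinear diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the behavior near extinction of the nonnegative finite-energy solutions of $\partial_t(u^{p^*-1})=\Delta_pu$ in $\rr^N$, for all $N\ge2$ and $1<p<N$. After rescaling, every such solution converges to a single Aubin--Talenti bubble, uniformly in relative error, at an explicit and optimal power rate. No symmetry, pointwise decay or smallness of the data is required. This extends the theorem of del Pino and S\'aez to $p\ne2$ and covers the fast $p$-Laplace evolution at the exponent $p=2N/(N+2)$. The proof expands the Sobolev energy, near one or several bubbles, in the quasi-norms of the finite element theory of the $p$-Laplacian.
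\end{abstract}

\maketitle

\section{Introduction}

We study the extinction of nonnegative solutions of
\begin{equation}\label{flow}
\partial_t(u^{q-1})=\Delta_pu\quad\text{in }\rr^N\times(0,\infty),\qquad u(0)=u_0\in\Wp(\rr^N),
\end{equation}
where $N\ge2$, $1<p<N$ and, throughout the paper,
\[
q=p^*=\frac{Np}{N-p},\qquad p'=\frac p{p-1},\qquad \beta=\frac{N-p}{p-1}.
\]
Up to a normalization, \eqref{flow} is the gradient flow of the Sobolev quotient $\|Du\|_p/\|u\|_q$. Its solutions vanish at a finite time $T$.

The positive solutions in $\Wp$ of $-\Delta_pW=W^{q-1}$ are the \emph{bubbles}
\[
U_{\mu,y}(x)=\mu^{-\frac{N-p}p}U\Big(\frac{x-y}\mu\Big),\qquad
U(x)=\frac{(N\beta^{p-1})^{1/(q-p)}}{(1+|x|^{p'})^{(N-p)/p}},
\]
with $\mu>0$ and $y\in\rr^N$; see \cite{DMMS,Sci,Vet}. Each bubble generates a separable solution of \eqref{flow}, for which
\begin{equation}\label{V}
V(t)=\Big[\frac{q-p}{q-1}(T-t)\Big]^{-\frac1{q-p}}u(t)
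\end{equation}
does not depend on time. The question is whether these solutions describe the extinction of all the others. Since the Sobolev embedding is not compact, $V(t)$ could a priori split into several bubbles, or follow a bubble whose center or scale degenerates.

The answer is classical when $p=2$. Then \eqref{flow} is the fast diffusion equation associated with the Yamabe flow, and del Pino and S\'aez \cite{dPS} proved convergence to one bubble, in relative error, for rapidly decaying data. Rates were obtained in \cite{CFM,FG,DNK}. The exclusion of bubbling in \cite{dPS} uses conformal invariance and the method of moving planes, following Ye \cite{Ye}.

There is no conformal invariance when $p\neq2$. The best known instance is $p=2N/(N+2)$, for which $q=2$ and \eqref{flow} is the fast $p$-Laplace evolution \cite{Vaz}. Its radial solutions can be transformed into radial solutions of a fast diffusion equation \cite{ISV}. For $p\geq 2$, the normalized flow in bounded domains was constructed in \cite{KMN}. On the stationary side, quantitative estimates near one bubble are given in \cite{FZ,LZ,CG}. We know of no result that identifies the extinction profile of nonradial solutions for any $p\neq2$.

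We measure the distance to a bubble $W$ by the squared quasi-norm
\[
\E_W(w)=\int_{\rr^N}(|DW|+|Dw|)^{p-2}|Dw|^2\,dx
\]
of Barrett and Liu \cite{BL}. We work with \emph{energy solutions}, that is, weak solutions obeying the energy inequality. They are defined in Section~\ref{sec:prel} and exist for every $0\le u_0\in\Wp$. Our main result is the following.

\begin{theorem}\label{main}
Let $N\ge2$ and $1<p<N$. Let $u$ be an energy solution of \eqref{flow} with $0\le u_0\not\equiv0$, and let $T$ be its extinction time. There are a bubble $W$ and a constant $C$ such that, for $t$ close to $T$,
\begin{equation}\label{rate}
\Big\|\frac{V(t)}W-1\Big\|_{L^\infty(\rr^N)}+\E_W(V(t)-W)^{1/2}\le C(T-t)^{\sigma},
\end{equation}
where
\begin{gather}
\sigma=\frac{(m_*-1)(m_*+N)}N,\label{sigma}\\
m_*=1-\frac N2+\frac12\sqrt{\Big(\frac Np-1\Big)^2+\frac{8N}{pp'}}+\frac12\sqrt{\Big(\frac N{p'}-1\Big)^2+\frac{8N}{pp'}}.\notag
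\end{gather}
The exponent is optimal: for some initial data, each term on the left of \eqref{rate} is bounded below by $c(T-t)^\sigma$, with $c>0$, for $t$ close to $T$.
\end{theorem}

One has $1<m_*\le2$, with $m_*=2$ only for $p=2$. Radial solutions converge with the exponent $(N+2)/N$ for every $p$ (Remark~\ref{radial}). Thus, when $p\ne2$, the optimal rate is strictly slower than the radial one.

For the $p$-Laplace evolution, square integrability of the datum is enough.

\begin{cor}\label{cor:plap}
Let $N\ge3$, $p=2N/(N+2)$ and $0\le u_0\in L^2(\rr^N)$, $u_0\not\equiv0$. The semigroup solution of $\partial_tu=\Delta_pu$ vanishes at a finite time $T$ and, for some bubble $W$,
\[
u(x,t)=\Big[\frac{4(T-t)}{N+2}\Big]^{\frac{N+2}4}W(x)\,\big(1+O((T-t)^\sigma)\big)
\]
as $t\uparrow T$, uniformly in $x\in\rr^N$.
\end{cor}

The proof has three main ingredients.
\begin{itemize}
\item The first is the idea used by Ignat and Zuazua \cite{IZ} to find the finite element error for the Sobolev constant. Near a bubble, the Sobolev norm controls the energy from above and from below only with the different powers $\min\{2,p\}$ and $\max\{2,p\}$, while the quasi-norm gives expansions of the same order on both sides. Their lower bound builds on \cite{FZ}; see also \cite{FP}. In our problem, matching orders are what produces exponential decay in the rescaled time.
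\item The second is an upper bound for the energy near an arbitrary number of bubbles (Proposition~\ref{static}). Excluding bubbling through a one-sided inequality of this kind is Brendle's strategy for the Yamabe flow \cite{Bre}. For $p\ne2$ the interaction between bubbles is nonlinear already at leading order. We do not compute it. We attach to each bubble a truncated remainder, and show that its quasi-norm enters the energy with a negative sign.
\item The third is the spectrum of the linearized operator, obtained by separation of variables as in \cite{FN,PV}. We pass from some exponential rate to the optimal one by following finitely many modes, in the spirit of \cite{BF,CMS}.
\end{itemize}

The first two ingredients already identify the profile, and we prove this statement first.

\begin{proposition}\label{conv}
In the setting of Theorem~\ref{main}, there are a bubble $W$ and constants $C,\sigma_0>0$ such that $\E_W(V(t)-W)\le C(T-t)^{\sigma_0}$ for $t$ close to $T$.
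\end{proposition}

Some questions remain open.
\begin{itemize}
\item {\it The Sobolev norm for $p>2$.} Estimate \eqref{rate} gives $\|D(V-W)\|_p\lesssim(T-t)^{\sigma\min\{1,2/p\}}$. We do not know whether this is optimal when $p>2$.
\item {\it Sign-changing data.} Our argument uses $u\ge0$, both in the classification of the profiles and in the sign of their interaction.
\item {\it Uniqueness.} Theorem~\ref{main} holds for every energy solution. We do not address uniqueness in this class when $q\neq2$.
\end{itemize}

The material is arranged as follows.
\begin{itemize}
\item Section~\ref{sec:prel} introduces energy solutions and the rescaled flow.
\item Section~\ref{sec:energy} studies the Sobolev energy near one and several bubbles.
\item Section~\ref{sec:proofs} proves Proposition~\ref{conv} and then Theorem~\ref{main}.
\item Section~\ref{sec:concl} contains final comments, and Appendix~\ref{app} the proofs of the technical lemmas.
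\end{itemize}

\section{Preliminaries on the flow}\label{sec:prel}

Integrals without a specified domain are over $\rr^N$. Implicit constants depend on $N$, $p$ and on auxiliary parameters that are held fixed, but never on time or on the index of a sequence.

\subsection{Elementary inequalities}
For $r>1$ and $a,t\ge0$ put $\phi_r(a;t)=(a+t)^{r-2}t^2$ and $\phi_r(t)=\phi_r(1;t)$. Let $A(\xi)=|\xi|^{p-2}\xi$ and $\Theta(\xi,\eta)=A(\xi+\eta)-A(\xi)$. The following facts are standard \cite{BL,DE}:
\begin{gather}
\Theta(\xi,\eta)\cdot\eta\simeq\tfrac1p|\xi+\eta|^p-\tfrac1p|\xi|^p-A(\xi)\cdot\eta\simeq\phi_p(|\xi|;|\eta|),\label{mono}\\
|\Theta(\xi,\eta)|\lesssim(|\xi|+|\eta|)^{p-2}|\eta|,\label{lip}\\
(a+t)^{r-2}ts\le\min\big\{\eps\phi_r(a;t)+C_\eps\phi_r(a;s),\ C_\eps\phi_r(a;t)+\eps\phi_r(a;s)\big\}.\label{young}
\end{gather}
With $q'=q/(q-1)$, their scalar versions give, for nonnegative $u,v\in L^q$,
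\begin{equation}\label{breg}
\B(u,v):=\int\Big(\frac{u^q}{q'}-u^{q-1}v+\frac{v^q}q\Big)\simeq\int\phi_q(v;|u-v|)\simeq\|u^{q/2}-v^{q/2}\|_2^2.
\end{equation}

Since $\max\{p,p'\}<N+p'$, we can fix $\alpha$ with
\[
\max\{1/p,1/p'\}<\alpha<1-\frac1{N+p'}.
\]
In particular $2\alpha>1$. For $\xi\ne0$ and $\theta=|\eta|/|\xi|$ we have
\begin{equation}\label{taylor}
|\Theta(\xi,\eta)-A'(\xi)\eta|\lesssim|\xi|^{p-1}\min\{\phi_p(\theta),\phi_p(\theta)^\alpha\}.
\end{equation}
Indeed, the left side is $O(|\xi|^{p-1}\theta^2)$ for $\theta\le1$ and $O(|\xi|^{p-1}\theta^{\max\{1,p-1\}})$ for $\theta\ge1$.

\subsection{Energy solutions}
Set
\[
E(u)=\frac1p\int|Du|^p,\qquad J(u)=E(u)-\frac1q\int|u|^q,\qquad J_0=J(U)=\frac1N\int U^q,
\]
and $c_q=4(q-1)/q^2$. An \emph{energy solution} is a nonnegative distributional solution $u\in L^\infty(0,\infty;\Wp)$ of \eqref{flow} such that $u^{q/2}\in H^1_{\rm loc}([0,\infty);L^2)$ and
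\begin{equation}\label{ei}
E(u(t_2))+c_q\int_{t_1}^{t_2}\|\partial_tu^{q/2}\|_2^2\,dt\le E(u(t_1))\qquad\text{for all }0\le t_1\le t_2.
\end{equation}

\begin{lemma}\label{exist}
For every $0\le u_0\in\Wp$ there is an energy solution.
\end{lemma}

We use the chain rule of Alt and Luckhaus \cite{AL} in the following form. Let $u\in C_tL^q\cap L^\infty_t\Wp$ be nonnegative, with $\partial_tu^{q-1}\in L^\infty_t(\Wp)'$. Let $\Phi(x,\cdot)$ be convex and $C^1$, with $\zeta=\partial_2\Phi(x,u^{q-1})\in L^\infty_t\Wp$ and $\int\Phi(x,u^{q-1})$ continuous in time. Then
\begin{equation}\label{chain}
\frac d{dt}\int\Phi(x,u^{q-1})=\langle\partial_tu^{q-1},\zeta\rangle.
\end{equation}
To see this, note that by convexity the increment of the integral over $[t,t+h]$ lies between the pairings of $u^{q-1}(t+h)-u^{q-1}(t)$ with $\zeta(t)$ and with $\zeta(t+h)$. Divide by $h$, integrate in $t$ and let $h\to0$.

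The next rescaling goes back to Berryman and Holland \cite{BH}.

\begin{lemma}\label{rescale}
Let $u$ be an energy solution with $u_0\not\equiv0$. There is $T\in(0,\infty)$ such that $u(t)\not\equiv0$ exactly for $t<T$. Define $\tau\in[\tau_0,\infty)$ and $v$ by
\[
T-t=\frac{q-1}{q-p}\,e^{-\frac{q-p}{q-1}\tau},\qquad v(\tau)=V(t).
\]
Then $\partial_\tau v^{q-1}=\Delta_pv+v^{q-1}$, and $\|v\|_q$ and $\|Dv\|_p$ stay between positive constants depending on $u_0$. Moreover,
\begin{gather}
J(v(\tau_2))+c_q\int_{\tau_1}^{\tau_2}\|\partial_\tau v^{q/2}\|_2^2\,d\tau\le J(v(\tau_1)),\qquad\tau_0\le\tau_1\le\tau_2,\label{diss}\\
\frac d{d\tau}\B(v,\varphi)\le J(\varphi)-J(v)+\B(v,\varphi),\qquad0\le\varphi\in\Wp.\label{evi}
\end{gather}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\subsection{Struwe's decomposition}
The following theorem is due to Struwe \cite{Str} for $p=2$ and to Alves \cite{Alv} and Mercuri--Willem \cite{MW} for the $p$-Laplacian. For the whole space, the full range of $p$ and the separation property, see \cite{ACG}.

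\begin{theorem}\label{struwe}
Let $u_n\ge0$ be bounded in $\Wp$, with $\Delta_pu_n+u_n^{q-1}\to0$ in $(\Wp)'$. Along a subsequence, there are an integer $\nu\ge0$ and bubbles $U_j=U_{\mu_j,y_j}$, $1\le j\le\nu$, depending on $n$, such that $u_n-\sum_jU_j\to0$ in $\Wp$, $J(u_n)\to\nu J_0$, and
\[
\frac{\mu_i}{\mu_j}+\frac{\mu_j}{\mu_i}+\frac{|y_i-y_j|^2}{\mu_i\mu_j}\to\infty\qquad(i\ne j).
\]
\end{theorem}

For $z=(\mu,y)$ write $u^z=\mu^{(N-p)/p}u(y+\mu\,\cdot)$. Working \emph{in the frame of} $U_z$ means applying this map to all functions, so that $U_z$ becomes $U$. It preserves the equations and the functionals above. In the frame of $U_j$, the other bubbles tend to $0$ and $u_n$ tends to $U$, locally in measure.

\section{The Sobolev energy near bubbles}\label{sec:energy}

We write $\E=\E_U$, $\Theta_w=\Theta(DU,Dw)$ and
\[
d\omega=U^q\,dx,\qquad(w,\varphi)=\int U^{q-2}w\varphi,\qquad H(w)=(w,w).
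\]
We also set $\bar w=\max\{-U,\min\{w,U\}\}$.

\subsection{The quasi-norm}
The equation for $U$ and \eqref{mono} give the two-sided expansion
\begin{equation}\label{expansion}
J(v)-J_0+\B(U,v)\simeq\E(v-U),\qquad0\le v\in\Wp.
\end{equation}
The next lemma collects the embeddings that we need. Related inequalities appear in \cite[Section~3]{FZ}.

\begin{lemma}\label{embed}
There is $r\in(2,2q/p)$ such that the following hold for $w\in\Wp$ and $s=w/U$.
\begin{enumerate}
\item[(i)] $\int(U^q+|DU|^p)\phi_p(|s|)+\E(\bar w)+\|w-\bar w\|_q^p\lesssim\E(w)$.
\item[(ii)] If $|w|\le U$, then $\int|s|^r\,d\omega\lesssim\E(w)^{r/2}$. The functions $w/\E(w)^{1/2}$ with $|w|\le U$, $w\ne0$, form a precompact subset of $L^2(U^{q-2}dx)$.
\item[(iii)] If $w\ge0$, $K=\int\phi_q(s)\,d\omega\lesssim1$ and $0<\lambda\le1$, then
\[
\int_{\{s>\lambda\}}\phi_q(s)\,d\omega\lesssim(K/\lambda^2)^{1-2/r}\,\E(w).
\]
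\end{enumerate}
\end{lemma}

\subsection{The linearized operator}
Let $Z_0=x\cdot DU+\frac{N-p}pU$ and $Z_k=\partial_kU$ for $1\le k\le N$. With $\sigma$ as in \eqref{sigma}, set
\[
\gamma_*=\frac{q-p}{q-1}\,\sigma,\qquad\text{so that}\qquad e^{-\gamma_*\tau}\simeq(T-t)^\sigma.
\]

\begin{lemma}\label{spectrum}
There are an orthonormal basis $(\varphi_i)_{i\ge0}$ of $L^2(U^{q-2}dx)$ and real numbers $\gamma_i$ such that
\begin{gather}
|\varphi_i|\le C_iU,\qquad|D\varphi_i|\le C_i|DU|(1+|x|^{-1}),\label{bounds}\\
\int A'(DU)Dw\cdot D\varphi_i=(q-1)(1+\gamma_i)(w,\varphi_i)\qquad\text{for all }w\in\Wp.\label{eigen}
\end{gather}
The function $\varphi_0$ is a multiple of $U$, and $\gamma_0<0$. The $\varphi_i$ with $\gamma_i=0$ span the same space as $Z_0,\dots,Z_N$. All the other $\gamma_i$ are at least $\gamma_*>0$. The value $\gamma_*$ is attained by a basis function $\varphi_*$ which is a positive radial function times $x_1x_2$.
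\end{lemma}

Lemmas~\ref{embed} and~\ref{spectrum} are proved in Appendix~\ref{app}.

\begin{cor}\label{linear}
For every $w\in\Wp$,
\begin{gather}
\int\Theta_w\cdot DU=(p-1)(w,U)+O(\E(w)),\label{lin0}\\
\int\Theta_w\cdot D\varphi_i=(q-1)(1+\gamma_i)(w,\varphi_i)+O(\E(w)^\alpha).\label{lini}
\end{gather}
For every $\eps>0$ there is an integer $M$ such that, if $|w|\le U$,
\begin{equation}\label{ehrling}
H(w)\le\eps\,\E(w)+\sum_{i\le M}(w,\varphi_i)^2.
\end{equation}
Finally, if $|w|\le U$,
\begin{equation}\label{cross}
\int|\Theta_w|\,|w|\,|D(\varphi_i/U)|\lesssim\E(w)^\alpha.
\end{equation}
\end{cor}

\begin{proof}
Formula \eqref{lin0} follows from \eqref{taylor} and $A'(\xi)\xi=(p-1)A(\xi)$. Near the origin $|DU|^p\simeq|x|^{p'}$, so the choice of $\alpha$ gives
\[
\int|DU|^p(1+|x|^{-1})^{\frac1{1-\alpha}}<\infty.
\]
Hence \eqref{lini} follows from \eqref{taylor}, \eqref{bounds}, \eqref{eigen} and H\"older's inequality. For \eqref{cross}, put $s=w/U$ and $\theta=|Dw|/|DU|$. We argue in the same way, using \eqref{lip}, Lemma~\ref{embed}(i) and the inequality
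\[
(1+\theta)^{p-2}\theta|s|\lesssim(\phi_p(\theta)+s^2)^\alpha,\qquad|s|\le1.
\]
Estimate \eqref{ehrling} holds because the tails of Parseval's series are uniformly small on the precompact set of Lemma~\ref{embed}(ii).
\end{proof}

\subsection{An upper bound near sums of bubbles}
The following proposition is the main step in the exclusion of bubbling.

\begin{proposition}\label{static}
Let $\nu\ge1$ be an integer and $\Lambda\ge1$. There are $\eps_0,C>0$, depending only on $N,p,\nu,\Lambda$, with the following property. Suppose that $0\le u\in\Wp$ and $0\le g\in L^q$ satisfy
\begin{equation}\label{resolvent}
-\Delta_pu=u^{q-1}+f,\qquad f=\Lambda(g^{q-1}-u^{q-1}),
\end{equation}
and that $\I:=\B(g,u)\le\eps_0$ and $|J(u)-\nu J_0|\le\eps_0$. Then
\[
J(u)\le\nu J_0+C\,\I.
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence of solutions with $\I_n\to0$, $J(u_n)\to\nu J_0$ and $J(u_n)-\nu J_0>n\I_n$. We drop the index $n$ and pass freely to subsequences.

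Let $\iota=\phi_q(u;|g-u|)$, so that $\int\iota\simeq\I$. By \eqref{young},
\begin{equation}\label{fyoung}
|f|\,s\le\eps\phi_q(u;s)+C_\eps\iota\quad(s\ge0),\qquad\text{and so}\qquad|f|u\le\eps u^q+C_\eps\iota.
\end{equation}
Testing \eqref{resolvent} with $u$ gives
\begin{equation}\label{density}
J(u)=\int\mathsf e,\qquad\mathsf e=\frac1Nu^q+\frac1pfu.
\end{equation}
Hence $u$ is bounded in $L^q$, and then in $\Wp$. Since $g^{q/2}-u^{q/2}\to0$ in $L^2$, we have $f\to0$ in $L^{q'}$. Also $|f|u\lesssim|g^{q/2}-u^{q/2}|(g+u)^{q/2}$, so that
\begin{equation}\label{fu}
\int|f|u\lesssim\I^{1/2}.
\end{equation}
Theorem~\ref{struwe} provides exactly $\nu$ bubbles $U_j$.

\smallskip\noindent\textit{Step} I. \textit{Truncated remainders.}
Let $\kappa\in(0,1)$ be a constant depending only on $N$ and $p$, to be fixed in Step II. Put
\[
w_j=\min\{u-U_j,\kappa U_j\},\qquad G_j=\{u<(1+\kappa)U_j\}.
\]
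Then $|w_j|\le U_j$. Let $\E_j$ and $H_j$ be the values of $\E(w_j)$ and $H(w_j)$ in the frame of $U_j$. By Lemma~\ref{embed}(i), $H_j\lesssim\E_j$.

After changing each $U_j$ by $o(1)$ in $\Wp$, we may assume that, in its frame,
\begin{equation}\label{orth}
(w_j,Z_k)=0,\qquad k=0,\dots,N.
\end{equation}
Indeed, in that frame consider the continuous maps
\[
z\longmapsto\big((\min\{u^z-U,\kappa U\},Z_k)\big)_{0\le k\le N}
\]
on a small closed ball around $z=(1,0)$, where $U^z\le(1+\kappa)U$. By dominated convergence, they converge uniformly to $z\mapsto((U^z-U,Z_k))_k$. This map vanishes at $(1,0)$, and its differential there is the Gram matrix of the $Z_k$. By degree theory, the former maps have zeros converging to $(1,0)$, which proves the claim.

We also have $\E_j\to0$. Indeed, $Dw_j=Du-DU_j$ in $G_j$ and $Dw_j=\kappa DU_j$ a.e.\ outside $G_j$. Convergence in measure in the frame of $U_j$ gives $\int_{G_j^c}|DU_j|^p\to0$. Convergence in measure in the frame of $U_i$, $i\ne j$, gives $\int_{G_j}|DU_i|^p\to0$. Hence $Dw_j\to0$ in $L^p$.

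\smallskip\noindent\textit{Step} II. \textit{The sign of the first-order term.}
We work in the frame of $U_j$ and write $w=w_j$, $G=G_j$. Let $\eta=1$ or $\eta=\varphi_i/U$. By \eqref{bounds}, $\zeta=\eta(\kappa U-w)$ belongs to $\Wp$. Both $\zeta$ and $D\zeta$ vanish a.e.\ outside $G$, and $u=U+w$ in $G$. Subtracting the equations for $u$ and $U$, we obtain
\begin{equation}\label{test}
\int\Theta_w\cdot D\zeta=\int\rho\,\zeta+\int_Gf\zeta,\qquad\rho=(U+w)^{q-1}-U^{q-1}.
\end{equation}
Here $\rho=(q-1)U^{q-2}w+O(U^{q-3}w^2)$. In $G$ we have $u+|w|\simeq U$, so \eqref{fyoung} gives
\begin{equation}\label{fw}
\int_G|f||w|\lesssim H_j+\I.
\end{equation}

Take $\eta=1$. In $G$ we have $\zeta=\kappa u-(1+\kappa)w$. By \eqref{lin0} and \eqref{fw}, identity \eqref{test} becomes
\[
\int\Theta_w\cdot Dw+\kappa\Big[(q-p)(w,U)+\int_Gfu\Big]=O(\kappa\E_j)+O(H_j+\I),
\]
with constants independent of $\kappa$. The first term is comparable to $\E_j$, by \eqref{mono}. We fix $\kappa$ so small that it absorbs $O(\kappa\E_j)$, and conclude that
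\begin{equation}\label{sign}
(q-p)\int U_j^{q-1}w_j+\int_{G_j}fu\le-c\,\E_j+C(H_j+\I).
\end{equation}

\smallskip\noindent\textit{Step} III. \textit{The lower-order term.}
Now take $\eta=\varphi_i/U$, so that $D\zeta=\kappa D\varphi_i-\eta Dw-wD\eta$. By \eqref{lini} and \eqref{cross}, the left side of \eqref{test} equals $\kappa(q-1)(1+\gamma_i)(w,\varphi_i)+O(\E_j^\alpha)$. Moreover,
\[
\int\rho\,\zeta=\kappa(q-1)(w,\varphi_i)+O(H_j),\qquad\int_G|f\zeta|\lesssim\I^{1/2}+H_j,
\]
where we used $|\zeta|\lesssim u+|w|$, \eqref{fu} and \eqref{fw}. Therefore
\[
|\gamma_i(w,\varphi_i)|\lesssim\E_j^\alpha+\I^{1/2}.
\]
If $\gamma_i=0$, then $(w,\varphi_i)=0$ by \eqref{orth}. Thus \eqref{ehrling} yields, for every $\eps>0$,
\begin{equation}\label{Hsmall}
H_j\le\eps\E_j+C_\eps(\E_j^{2\alpha}+\I).
\end{equation}

\smallskip\noindent\textit{Step} IV. \textit{The exterior region.}
Let $F=\rr^N\setminus\bigcup_jG_j$, $\widehat U=\max_jU_j$, $\widehat\E=\sum_j\E_j$ and $\psi=(u-(1+\kappa)\widehat U)_+$. Since $w_j=\kappa U_j$ on $F$ for all $j$,
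\[
\int_F|D\widehat U|^p\lesssim\widehat\E,\qquad\int_Fu^q\lesssim\sum_jH_j+\|\psi\|_q^q.
\]
On $\{\psi>0\}$ we have $|D\psi|^p\lesssim A(Du)\cdot D\psi+C|D\widehat U|^p$. We test \eqref{resolvent} with $\psi\le u$ and use \eqref{fyoung} and Sobolev's inequality. This gives
\[
\|\psi\|_q^p\lesssim\widehat\E+\I+\|\psi\|_q^q.
\]
Now $\sum_jU_j-\widehat U\le\sum_{i\ne j}\min\{U_i,U_j\}$, which tends to $0$ in $L^q$ by dominated convergence. Hence $\|\psi\|_q\to0$, and the last term can be absorbed. Since $q>p$, we obtain
\begin{equation}\label{outer}
\int_Fu^q\le C\sum_jH_j+o(\widehat\E+\I).
\end{equation}

\smallskip\noindent\textit{Step} V. \textit{Conclusion.}
By \eqref{fyoung}, $0\le\mathsf e+C\iota\lesssim u^q+\iota$ for a suitable $C$. The overlaps of the sets $G_j$ therefore do no harm, and \eqref{density} gives
\[
J(u)\le\sum_j\int_{G_j}\mathsf e+C\int_Fu^q+C\I.
\]
Furthermore,
\[
\frac1N\int_{G_j}u^q\le\frac1N\int(U_j+w_j)^q\le J_0+\frac qN\int U_j^{q-1}w_j+CH_j.
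\]
Since $q/N=(q-p)/p$, the first-order terms in $\int_{G_j}\mathsf e$ add up to $1/p$ times the left side of \eqref{sign}. Together with \eqref{outer}, this gives
\[
J(u)-\nu J_0\le-c\,\widehat\E+C\sum_jH_j+C\I+o(\widehat\E).
\]
We apply \eqref{Hsmall} with $\eps$ small, and use $\E_j\to0$ and $2\alpha>1$. It follows that $J(u)-\nu J_0\le C\I$ for large $n$, a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

Let $v$ be the rescaled solution of Lemma~\ref{rescale}, and write $J(\tau)=J(v(\tau))$.

\begin{proof}[Proof of Proposition \ref{conv}]
\textit{Step} I. \textit{Comparison with an implicit step.}
Fix $\tau\ge\tau_0$, and set $g=v(\tau)$ and $\cD_\tau=J(\tau)-J(\tau+1)$. By \eqref{diss},
\begin{equation}\label{osc}
\|v(\tau')^{q/2}-v(\tau)^{q/2}\|_2^2\lesssim\cD_\tau\qquad(\tau\le\tau'\le\tau+1).
\end{equation}
Let $\Lambda>1$, and let $\hat v_\tau$ minimize the convex coercive functional
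\[
\varphi\longmapsto E(\varphi)+\frac{\Lambda-1}q\int|\varphi|^q-\Lambda\int g^{q-1}\varphi
\]
on $\Wp$. Then $\hat v_\tau$ is nonnegative and solves \eqref{resolvent}. Put $\I_\tau=\B(g,\hat v_\tau)$. On nonnegative functions, the functional differs from $J(\varphi)+\Lambda\B(g,\varphi)$ by a constant. Comparing with $\varphi=g$, we get
\[
J(\hat v_\tau)+\Lambda\I_\tau\le J(\tau).
\]
On the other hand, integrate \eqref{evi} over $[\tau,\tau+1]$ with $\varphi=\hat v_\tau$. By \eqref{breg} and \eqref{osc},
\[
J(\tau+1)\le J(\hat v_\tau)+C_1(\I_\tau+\cD_\tau),
\]
where $C_1$ depends only on $q$. With the choice $\Lambda=C_1+1$, these two inequalities give
\begin{equation}\label{step}
\I_\tau\lesssim\cD_\tau,\qquad J(\tau+1)-C\cD_\tau\le J(\hat v_\tau)\le J(\tau).
\end{equation}

\smallskip\noindent\textit{Step} II. \textit{Exponential decay.}
The function $J(\tau)$ is bounded and decreases to a limit $J_\infty$. Thus $\cD_\tau\to0$, $\I_\tau\to0$ and $J(\hat v_\tau)\to J_\infty$. The functions $\hat v_\tau$ are bounded in $\Wp$, stay away from $0$ in $L^q$, and solve \eqref{resolvent} with $f\to0$ in $L^{q'}$. Theorem~\ref{struwe} gives $J_\infty=\nu J_0$ with $\nu\ge1$.

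Put $\Delta(\tau)=J(\tau)-\nu J_0\ge0$. By \eqref{step} and Proposition~\ref{static}, there are $\delta_0,C>0$, depending only on $N,p,\nu$, such that
\[
\Delta(\tau+1)\le C\big(\Delta(\tau)-\Delta(\tau+1)\big)\qquad\text{whenever }\Delta(\tau)\le\delta_0^2.
\]
So, if $\Delta(\tau_1)\le\delta^2\le\delta_0^2$, then $\Delta$ decays exponentially from time $\tau_1$ on. Summing the square roots of \eqref{osc} over unit intervals, we find that $v(\tau)$ converges in $L^q$ to some $W$, and that
\begin{equation}\label{firstrate}
\Delta(\tau)+\|v(\tau)^{q/2}-W^{q/2}\|_2^2\le C\delta^2e^{-2b(\tau-\tau_1)},\qquad\tau\ge\tau_1.
\end{equation}
Here $b>0$ and $C$ depend only on $N,p,\nu$.

\smallskip\noindent\textit{Step} III. \textit{There is only one bubble.}
We also have $\hat v_\tau\to W$ in $L^q$. A sequence that converges in $L^q$ tends weakly to zero in any sequence of frames whose parameters leave every compact subset of $(0,\infty)\times\rr^N$. Hence the parameters of all the bubbles in the decomposition of $\hat v_\tau$ stay in a compact set. The separation property in Theorem~\ref{struwe} forces $\nu=1$, and $W$ is a bubble. By \eqref{expansion} and \eqref{firstrate},
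\begin{equation}\label{start}
\E_W(v(\tau)-W)\le C\delta^2e^{-2b(\tau-\tau_1)},\qquad\tau\ge\tau_1.
\end{equation}
Returning to the variable $t$, we obtain the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We now know that $J(\tau)$ decreases to $J_0$. Suppose that $\Delta(\tau_1)\le\delta^2$, with $\delta$ small in terms of $N$ and $p$. We shift time so that $\tau_1=0$, and work in the frame of $W$. Put
\[
w=v-U,\qquad\E(\tau)=\E(w(\tau)),\qquad\cH(\tau)=\B(v,U),\qquad P_i(\tau)=\int(v^{q-1}-U^{q-1})\varphi_i.
\]
The constants below do not depend on the solution or on $\delta$.

\smallskip\noindent\textit{Step} I. \textit{The rate in the quasi-norm.}
By Lemma~\ref{embed}(i) and the smallness of $\E$,
\begin{equation}\label{HE}
\cH\simeq\int\phi_q(|w|/U)\,d\omega\lesssim H(\bar w)+\E^{q/p}\lesssim\E.
\end{equation}
For $s\ge-1$ we have $|(1+s)^{q-1}-1-(q-1)s|+(s-1)_+\lesssim\phi_q(|s|)$. Hence
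\begin{equation}\label{Pw}
P_i=(q-1)(w,\varphi_i)+O(\cH)=(q-1)(\bar w,\varphi_i)+O(\cH),\qquad|P_i|\lesssim\cH^{1/2}.
\end{equation}
Testing the equation with $\varphi_i$ gives $P_i'=P_i-\int\Theta_w\cdot D\varphi_i$. By \eqref{lini} and \eqref{Pw},
\begin{equation}\label{ode}
P_i'+\gamma_iP_i=O(\E^\alpha).
\end{equation}

Next, \eqref{evi} and \eqref{expansion} give
\begin{equation}\label{Hprime}
\cH'\le-\Delta+\cH\le-c\,\E+C\cH.
\end{equation}
By \eqref{ehrling}, \eqref{HE} and \eqref{Pw}, for each $\eps>0$ we have $\cH\le\eps\E+C\sum_{i\le M}P_i^2$ for some $M$, provided that $\delta$ is small. Fixing $\eps$ small enough, we deduce that
\begin{equation}\label{Hode}
\cH'+(2\gamma_*+1)\cH\le C\sum_{i\le M}P_i^2.
\end{equation}

Suppose that $\E\lesssim\delta^2e^{-2b\tau}$ for some $b>0$ with $2\alpha b\ne\gamma_*$, and let $b'=\min\{2\alpha b,\gamma_*\}$. If $\gamma_i\le0$, we integrate \eqref{ode} from $+\infty$, where $P_i$ vanishes. If $\gamma_i\ge\gamma_*$, we integrate it from $0$. Since $\delta^{2\alpha}\le\delta$, both cases give $|P_i|\lesssim\delta e^{-b'\tau}$. Then \eqref{Hode} gives $\cH\lesssim\delta^2e^{-2b'\tau}$. Integrating the first inequality in \eqref{Hprime} over $[\tau,\tau+1]$ gives the same bound for $\Delta(\tau+1)$. By \eqref{expansion}, $\E\lesssim\delta^2e^{-2b'\tau}$.

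We start from \eqref{start}, decreasing $b$ so that $(2\alpha)^kb\neq\gamma_*$ for all $k$. Since $2\alpha>1$, finitely many iterations yield
\begin{equation}\label{sharp}
\cH(\tau)+\E(\tau)\lesssim\delta^2e^{-2\gamma_*\tau},\qquad\tau\ge0.
\end{equation}

\smallskip\noindent\textit{Step} II. \textit{The relative error.}
We use De Giorgi's iteration. Fix $\bar\tau\ge1$, a sign $\pm$ and $l\in(0,1/4]$. For $n\ge0$ set
\[
k_n=1\pm l(2-2^{-n}),\qquad t_n=\bar\tau-\tfrac12-2^{-n-1},\qquad y_n=(v-k_nU)_\pm.
\]
Define
\[
F_n(\tau)=(q-1)\int_{\{y_n>0\}}\int_{k_n}^{v/U}s^{q-2}(s-k_n)\,ds\,d\omega\simeq\int\phi_q(y_n/U)\,d\omega.
\]
By \eqref{chain}, $F_n'=\pm\langle\partial_\tau v^{q-1},y_n\rangle$. We subtract the equation $-\Delta_p(k_nU)=k_n^{p-1}U^{q-1}$ and use \eqref{mono}. Since $|k_n^{p-1}-k_n^{q-1}|\lesssim l$, this gives
\[
F_n'+c\,\E(y_n)\le\int|v^{q-1}-k_n^{p-1}U^{q-1}|\,y_n\lesssim F_n+l^2\omega(\{y_n>0\}).
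\]
Put $Y_n=\int_{t_n}^{\bar\tau}\big(l^{-2}F_n+\omega(\{y_n>0\})\big)\,d\tau$. A cutoff in time yields
\[
\sup_{[t_{n+1},\bar\tau]}F_n+\int_{t_{n+1}}^{\bar\tau}\E(y_n)\,d\tau\lesssim2^nl^2Y_n.
\]

With $\lambda=2^{-n-1}l$, we have $\{y_{n+1}>0\}=\{y_n>\lambda U\}$. Since $F_n\lesssim\cH\lesssim 1$, Lemma~\ref{embed}(iii) gives
\[
l^{-2}F_{n+1}+\omega(\{y_{n+1}>0\})\lesssim\lambda^{-2}(F_n/\lambda^2)^{1-2/r}\E(y_n).
\]
Therefore $Y_{n+1}\le C^{n+1}Y_n^{2-2/r}$, and $2-2/r>1$. It follows that $Y_n\to0$ if $Y_0$ is below a constant depending only on $N$ and $p$.

Now $Y_0\lesssim l^{-2}\sup_{[\bar\tau-1,\bar\tau]}\cH$. By \eqref{sharp}, the condition on $Y_0$ holds for $l=C\delta e^{-\gamma_*\bar\tau}$ with $C$ large, and $l\le1/4$ if $\delta$ is small. Using both signs and the continuity of $v$ in $L^q$, we obtain
\[
\|v(\bar\tau)/U-1\|_\infty\le2l\lesssim\delta e^{-\gamma_*\bar\tau}.
\]
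Together with \eqref{sharp}, this proves \eqref{rate}.

\smallskip\noindent\textit{Step} III. \textit{Optimality.}
Let $\psi=\chi(|x|)x_1x_2$, with $0\le\chi\in C_c^\infty(0,\infty)$ and $\chi\not\equiv0$. Then $(\psi,\varphi_*)>0$. For small $\delta$, consider an energy solution with $u_0=U+\delta\psi$. We have $v(\tau_0)=\lambda u_0$ for some $\lambda>0$. The Sobolev quotient of $u_0$ is a smooth function of $\delta$, minimal at $\delta=0$. Hence
\[
J(\tau_0)\le\max_{\lambda'>0}J(\lambda'u_0)=\frac1N\Big(\frac{\|Du_0\|_p}{\|u_0\|_q}\Big)^N\le J_0+C\delta^2.
\]
The previous estimates thus hold from $\tau_1=\tau_0$, and we shift this time to $0$.

Let $W=U_z$ be the limit. By \eqref{firstrate}, $\|(\lambda u_0)^{q/2}-U_z^{q/2}\|_2\lesssim\delta$. All bubbles have the same $L^q$ norm, so $\lambda=1+O(\delta)$ and $\|U^{q/2}-U_z^{q/2}\|_2\lesssim\delta$. This implies $z\to(1,0)$ as $\delta\to0$. The linear independence of the $Z_k$ then gives $z=(1,0)+O(\delta)$.

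Let $P_*$ be the projection corresponding to $\varphi_*$, in the frame of $W$. Then
\[
P_*(0)=\int\big[\lambda^{q-1}(U^z+\delta\psi^z)^{q-1}-U^{q-1}\big]\varphi_*.
\]
The right side is a $C^1$ function of $(\lambda,z,\delta)$ which vanishes at $(1,(1,0),0)$. Its derivatives in $\lambda$ and $z$ vanish there too, because $\varphi_*$ is orthogonal to $U$ and to the $Z_k$. Thus $P_*(0)=(q-1)(\psi,\varphi_*)\delta+o(\delta)$. By \eqref{ode} and \eqref{sharp},
\[
|e^{\gamma_*\tau}P_*(\tau)-P_*(0)|\lesssim\delta^{2\alpha}\int_0^\infty e^{-(2\alpha-1)\gamma_*s}\,ds=o(\delta).
\]
So $P_*(\tau)\gtrsim\delta e^{-\gamma_*\tau}$ for small $\delta$. By \eqref{HE} and \eqref{Pw}, the quantity $|P_*|$ is bounded by a multiple of $\E^{1/2}$ and by a multiple of $\|v/U-1\|_\infty$. This proves both lower bounds.
\end{proof}

\begin{remark}\label{radial}
If $u$ is radial, then $P_i\equiv0$ for the nonradial basis functions. Among the radial ones, the first positive $\gamma_i$ corresponds to $m=2$ in \eqref{gammas} below. Steps I and II then give \eqref{rate} with the exponent $(N+2)/N$.
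\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:plap}]
Here $q=2$, and the equation is the gradient flow in $L^2$ of the convex lower semicontinuous functional $E$. Its resolvents preserve positivity. By \cite[Chapter~III]{Brz}, $u(t_0)\in\Wp$ for every $t_0>0$, and the energy identity holds from $t_0$ on. For small $t_0$ we have $u(t_0)\not\equiv0$, and Theorem~\ref{main} applies to $u(t_0+\cdot)$.
\end{proof}

\section{Conclusions and perspectives}\label{sec:concl}

For every $1<p<N$, a nonnegative energy solution of \eqref{flow} vanishes like a separable solution, and the optimal rate is set by a quadrupole mode of the linearized operator. The quasi-norm enters twice. Near several bubbles, it gives the sign of their interaction and so restores compactness. Near one bubble, it makes the nonlinear terms of higher order, although the equation is degenerate or singular at the center of the bubble and at infinity.

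In a bounded domain, the boundary contributes to the energy with the opposite sign, and Proposition~\ref{static} cannot be expected to hold as stated. The description of extinction in that setting, for $p\ne2$, would require a finer expansion.

\appendix
\section{Proofs of auxiliary results}\label{app}

\subsection{Proof of Lemma \ref{exist}}
We use the implicit Euler scheme, as in \cite{AL}. Given $h>0$ and $u^0=u_0$, convex minimization provides $0\le u^k\in\Wp$ with
\[
(u^k)^{q-1}-(u^{k-1})^{q-1}=h\Delta_pu^k.
\]
By the Cauchy--Schwarz inequality, $(a^{q-1}-b^{q-1})(a-b)\ge c_q(a^{q/2}-b^{q/2})^2$. Testing with $u^k-u^{k-1}$, we therefore get
\begin{equation}\label{disc}
E(u^k)+\frac{c_q}h\big\|(u^k)^{q/2}-(u^{k-1})^{q/2}\big\|_2^2\le E(u^{k-1}).
\end{equation}

Let $u_h=u^k$ on $((k-1)h,kh]$. By \eqref{disc}, Rellich's theorem and a diagonal argument, along a subsequence $u_h(t)\to u(t)$ weakly in $\Wp$ and locally in measure, for every $t$. Moreover, $u^{q/2}\in H^1_{\rm loc}([0,\infty);L^2)$, $A(Du_h)\rightharpoonup\Xi$ weakly-$*$ in $L^\infty_tL^{p'}$, and $\partial_tu^{q-1}=\operatorname{div}\Xi$. Testing the scheme with $u^k$, and then using Fatou's lemma and \eqref{chain}, we find
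\[
\limsup_{h\to0}\int_0^t\!\!\int|Du_h|^p\le\frac1{q'}\int\big(u_0^q-u(t)^q\big)=\int_0^t\!\!\int\Xi\cdot Du.
\]
Hence $\int_0^t\int(A(Du_h)-A(Du))\cdot D(u_h-u)\to0$. By \eqref{mono}, $Du_h\to Du$ in $L^p(\rr^N\times(0,t))$, and $\Xi=A(Du)$. Passing to the limit in \eqref{disc} gives \eqref{ei} for a.e.\ $t_1$ and all $t_2\ge t_1$.

For an arbitrary $t_1$, \eqref{chain} and convexity give
\[
\frac d{dt}\B(u(t),u(t_1))\le E(u(t_1))-E(u(t)).
\]
So the mean of $E(u)$ over each interval $(t_1,t_1+\eps)$ is at most $E(u(t_1))$. Hence there are admissible initial times decreasing to $t_1$ at which $E(u)\le E(u(t_1))$, and \eqref{ei} follows. \qed

\subsection{Proof of Lemma \ref{rescale}}
Let $Y=\int u^q$ and $E=E(u(t))$. By \eqref{chain}, $Y'=-q'pE$. Also $(Y')^2\le4Y\|\partial_tu^{q/2}\|_2^2$. While $Y>0$, inequality \eqref{ei} therefore gives, in the sense of measures,
\[
dE\le-c_q\frac{(Y')^2}{4Y}\,dt=\frac pq\,\frac EY\,dY.
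\]
Thus $R=pE\,Y^{-p/q}$ is nonincreasing, and it is bounded away from zero by Sobolev's inequality. Since $(Y^{p/N})'=-\frac{q-p}{q-1}R$, the extinction time is finite and positive. Furthermore, $\|v(\tau)\|_q^{q-p}$ is the mean of $R$ over $(t,T)$. This proves the bounds on $v$.

Since $u(t)=e^{-\tau/(q-1)}v(\tau)$, the equation for $v$ follows by differentiation, and \eqref{ei} becomes
\[
dE(v)\le\Big(\frac p{q-1}E(v)-c_q\Big\|\partial_\tau v^{q/2}-\frac{q'}2v^{q/2}\Big\|_2^2\Big)d\tau.
\]
We expand the square and use $\frac d{d\tau}\int v^q=q'\big(\int v^q-pE(v)\big)$. This gives \eqref{diss}. Finally, by \eqref{chain} and convexity,
\[
\frac d{d\tau}\B(v,\varphi)=\langle\partial_\tau v^{q-1},v-\varphi\rangle\le E(\varphi)-E(v)+\int v^{q-1}(v-\varphi),
\]
which is \eqref{evi}. \qed

\subsection{Proof of Lemma \ref{embed}}
Put $\theta=|Dw|/|DU|$, so that $\E(w)=\int|DU|^p\phi_p(\theta)$.

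(i) The function $\psi(s)=(1+s^2)^{p/2}-1$ satisfies $\psi(s)\simeq\phi_p(|s|)$ and $s\psi'\ge\min\{2,p\}\psi$. For $w\in C_c^\infty$, test the equation for $U$ with $U\psi(s)$. This gives
\[
\int U^q\psi(s)+\int|DU|^p\big(s\psi'(s)-\psi(s)\big)\le\int|DU|^p|\psi'(s)|\,\theta.
\]
The bound for the first term in (i) follows from \eqref{young}. It extends to $\Wp$ by Fatou's lemma, since $\E$ is continuous on $\Wp$. In particular,
\[
\int_{\{|w|>U\}}\big(|DU|^p+|Dw|^p\big)\lesssim\E(w).
\]
This bounds $\E(\bar w)$ and, by Sobolev's inequality, $\|w-\bar w\|_q^p$.

(ii) Let $|s|\le1$, so that $|s|\theta\lesssim s^2+\phi_p(\theta)$. On $\Omega_R=\{R\le|x|<2R\}$, with $R\ge1$, we have $|DU|^p\simeq R^{-N-\beta}$, $U^q\simeq R^{-N-\beta-p'}$ and $R|Ds|\lesssim\theta+|s|$. By (i),
\begin{equation}\label{annulus}
\int_{\Omega_R}\big(s^2+R|D(s^2)|\big)\lesssim R^{N+\beta}\E(w).
\end{equation}
We claim that $\int_{B_1}(s^2+|D(s^2)|)\lesssim\E(w)$ as well. It suffices to bound $\int_{B_1}|w||Dw|$.

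If $p\le2$, then $|w||Dw|\lesssim w^2+\phi_p(|DU|;|Dw|)$ in $B_1$, because $w$ and $DU$ are bounded. If $p>2$, then $|DU|^{p-2}\gtrsim|x|$ in $B_1$. Integrating $w^2$ against the divergence of $(1-|x|)x/|x|$, we get
\[
(N-1)\int_{B_1}\frac{w^2}{|x|}\le\int_{B_1}\big(Nw^2+2|w||Dw|\big).
\]
Since $2|w||Dw|\le w^2/(2|x|)+2|x||Dw|^2$, the claim follows in this case too.

Choose $2<r<\min\{2N/(N-1),2q/p\}$. The embedding $W^{1,1}\subset L^{r/2}$ on an annulus, applied to $s^2$, and \eqref{annulus} give
\[
\int_{\Omega_R}|s|^r\,d\omega\lesssim R^{-\beta-p'+\beta r/2}\,\E(w)^{r/2}.
\]
The exponent of $R$ is negative because $q/p=1+p'/\beta$. Summing over dyadic $R$ and adding $B_1$, we obtain the $L^r$ bound.

The functions $s|s|/\E(w)$ are bounded in $W^{1,1}_{\rm loc}$. So every sequence of functions $s/\E(w)^{1/2}$ has a subsequence converging a.e. By the $L^r$ bound and Vitali's theorem, it converges in $L^2(\omega)$.

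(iii) Let $\bar s=\min\{s,1\}$, so that $\phi_q(s)\simeq\bar s^2+(s-\bar s)^q$. By (i), (ii) and the inequalities of H\"older and Chebyshev,
\[
\int_{\{s>\lambda\}}\bar s^2\,d\omega\lesssim(K/\lambda^2)^{1-2/r}\E(w),\qquad\|w-\bar w\|_q^q\lesssim K^{1-p/q}\E(w).
\]
Since $1-p/q>1-2/r$, this proves (iii). \qed

\subsection{Proof of Lemma \ref{spectrum}}
Put $t=(1+|x|^{p'})^{-1}\in(0,1)$. Direct computation gives $|x|\,\partial_{|x|}t=-p't(1-t)$ and
\[
|DU|=\beta U\,\frac{1-t}{|x|},\qquad\frac{U^2|DU|^{p-2}}{|x|^2}=\frac{U^q}{N\beta\,t(1-t)}.
\]
The radial part of $\omega$ is a multiple of $t^{N/p-1}(1-t)^{N/p'-1}dt$.

Let $L\varphi=-\operatorname{div}(A'(DU)D\varphi)$. We have $LU=(p-1)U^{q-1}$. The matrix $A'(DU)$ equals $|DU|^{p-2}$ in the tangential directions and $(p-1)|DU|^{p-2}$ in the radial one. Hence, if $\varphi=U\psi(t)Y_\ell$ with $Y_\ell$ a spherical harmonic of degree $\ell$, then for $x\ne0$
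\begin{gather*}
L\varphi=U^{q-1}\Big[(p-1)\psi+\frac{q-p}N\,\mathcal A_\ell\psi\Big]Y_\ell,\\
\mathcal A_\ell\psi=-t(1-t)\psi''-\Big(\frac Np-Nt\Big)\psi'+\frac{\ell(\ell+N-2)}{pp'\,t(1-t)}\,\psi.
\end{gather*}

Set $a_0=b_0=0$. For $\ell\ge1$, let $a_\ell$ and $b_\ell$ be the positive roots of
\[
a\Big(a+\frac Np-1\Big)=\frac{\ell(\ell+N-2)}{pp'}=b\Big(b+\frac N{p'}-1\Big).
\]
They are strictly increasing in $\ell$, with $a_1=1/p'$ and $b_1=1/p$. The substitution $\psi=t^{a_\ell}(1-t)^{b_\ell}Q$ turns $\mathcal A_\ell$ into a constant plus the Jacobi operator with weight
\[
t^{2a_\ell+N/p-1}(1-t)^{2b_\ell+N/p'-1}.
\]
If $Q$ is the orthogonal polynomial of degree $k$ for this weight, then $\mathcal A_\ell\psi=m(m+N-1)\psi$ with $m=a_\ell+b_\ell+k$. Thus $L\varphi=(q-1)(1+\gamma)U^{q-2}\varphi$, where
\begin{equation}\label{gammas}
\gamma=\frac{q-p}{q-1}\cdot\frac{(m-1)(m+N)}N.
\end{equation}

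Jacobi polynomials and spherical harmonics are complete, so these functions, once normalized, form an orthonormal basis. The bounds \eqref{bounds} follow from their explicit form, since $p'b_\ell\ge p'-1$ for $\ell\ge1$. These bounds give $A'(DU)D\varphi_i\in L^{p'}$ and $U^{q-2}\varphi_i\in L^{q'}$. Since $C_c^\infty(\rr^N\setminus\{0\})$ is dense in $\Wp$, we obtain \eqref{eigen}.

The value $m=0$ occurs only for $(\ell,k)=(0,0)$, which gives $U$. The value $m=1$ occurs only for $(0,1)$ and $(1,0)$, which give
\[
Z_0=\beta U\Big(t-\frac1p\Big),\qquad Z_j=-\beta U\,t^{1/p'}(1-t)^{1/p}\frac{x_j}{|x|}.
\]
All the other values are at least $\min\{2,a_2+b_2\}$, and $a_2+b_2=m_*>1$. The pair $(2,0)$, with $Y_2=x_1x_2/|x|^2$, gives $\varphi_*$.

It remains to check that $m_*\le2$. Let $X_1,X_2$ be the two radicands in the definition of $m_*$, and let $d=(1/p-1/p')^2<1$. Then
\[
X_1+X_2=\tfrac12(N+2)^2+\tfrac12N(N-8)d<(N+2)^2,\qquad(X_1-X_2)^2=N^2(N-2)^2d.
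\]
Consequently,
\[
\big((N+2)^2-X_1-X_2\big)^2-4X_1X_2=32N(N+1)\,d.
\]
Hence $\sqrt{X_1}+\sqrt{X_2}\le N+2$, that is, $m_*\le2$, with equality only for $p=2$. \qed

\begin{thebibliography}{99}
\bibitem{AL} H. W. Alt and S. Luckhaus, Quasilinear elliptic-parabolic differential equations, \emph{Math. Z.} 183 (1983), 311--341.
\bibitem{Alv} C. O. Alves, Existence of positive solutions for a problem with lack of compactness involving the $p$-Laplacian, \emph{Nonlinear Anal.} 51 (2002), 1187--1206.
\bibitem{ACG} C. A. Antonini, G. Ciraolo and M. Gatti, On the anisotropic critical $p$-Laplace equation: classification, decomposition, and stability results, arXiv:2604.13758.
\bibitem{BL} J. W. Barrett and W. B. Liu, Finite element approximation of the $p$-Laplacian, \emph{Math. Comp.} 61 (1993), 523--537.
\bibitem{BH} J. G. Berryman and C. J. Holland, Stability of the separable solution for fast diffusion, \emph{Arch. Rational Mech. Anal.} 74 (1980), 379--388.
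\bibitem{BF} M. Bonforte and A. Figalli, Sharp extinction rates for fast diffusion equations on generic bounded domains, \emph{Comm. Pure Appl. Math.} 74 (2021), 744--789.
\bibitem{Bre} S. Brendle, Convergence of the Yamabe flow for arbitrary initial energy, \emph{J. Differential Geom.} 69 (2005), 217--278.
\bibitem{Brz} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.
\bibitem{CMS} B. Choi, R. J. McCann and C. Seis, Asymptotics near extinction for nonlinear fast diffusion on a bounded domain, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
\bibitem{CFM} G. Ciraolo, A. Figalli and F. Maggi, A quantitative analysis of metrics on $\rr^n$ with almost constant positive scalar curvature, with applications to fast diffusion flows, \emph{Int. Math. Res. Not.} (2018), 6780--6797.
\bibitem{CG} G. Ciraolo and M. Gatti, On the stability of the critical $p$-Laplace equation, \emph{J. Funct. Anal.} 291 (2026), 111575.
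\bibitem{DMMS} L. Damascelli, S. Merch\'an, L. Montoro and B. Sciunzi, Radial symmetry and applications for a problem involving the $-\Delta_p(\cdot)$ operator and critical nonlinearity in $\rr^N$, \emph{Adv. Math.} 265 (2014), 313--335.
\bibitem{DNK} N. De Nitti and T. K\"onig, Stability with explicit constants of the critical points of the fractional Sobolev inequality and applications to fast diffusion, \emph{J. Funct. Anal.} 285 (2023).
\bibitem{dPS} M. del Pino and M. S\'aez, On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$, \emph{Indiana Univ. Math. J.} 50 (2001), 611--628.
\bibitem{DE} L. Diening and F. Ettwein, Fractional estimates for non-differentiable elliptic systems with general growth, \emph{Forum Math.} 20 (2008), 523--556.
\bibitem{FG} A. Figalli and F. Glaudo, On the sharp stability of critical points of the Sobolev inequality, \emph{Arch. Ration. Mech. Anal.} 237 (2020), 201--258.
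\bibitem{FN} A. Figalli and R. Neumayer, Gradient stability for the Sobolev inequality: the case $p\ge2$, \emph{J. Eur. Math. Soc.} 21 (2019), 319--354.
\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, Sharp gradient stability for the Sobolev inequality, \emph{Duke Math. J.} 171 (2022), 2407--2459.
\bibitem{FP} R. L. Frank and J. W. Peteranderl, The sharp $\sigma_2$-curvature inequality on the sphere in quantitative form, arXiv:2412.12819.
\bibitem{ISV} R. G. Iagar, A. S\'anchez and J. L. V\'azquez, Radial equivalence for the two basic nonlinear degenerate diffusion equations, \emph{J. Math. Pures Appl.} 89 (2008), 1--24.
\bibitem{IZ} L. I. Ignat and E. Zuazua, Optimal convergence rates for the finite element approximation of the Sobolev constant, arXiv preprint, 2025.
\bibitem{KMN} T. Kuusi, M. Misawa and K. Nakamura, Global existence for the $p$-Sobolev flow, \emph{J. Differential Equations} 279 (2021), 245--281.
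\bibitem{LZ} G. Liu and Y. R.-Y. Zhang, Sharp stability for critical points of the Sobolev inequality in the absence of bubbling, arXiv:2503.02340.
\bibitem{MW} C. Mercuri and M. Willem, A global compactness result for the $p$-Laplacian involving critical nonlinearities, \emph{Discrete Contin. Dyn. Syst.} 28 (2010), 469--493.
\bibitem{PV} A. Pistoia and G. Vaira, Nondegeneracy of the bubble for the critical $p$-Laplace equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 151 (2021), 151--168.
\bibitem{Sci} B. Sciunzi, Classification of positive $\mathcal D^{1,p}(\rr^N)$-solutions to the critical $p$-Laplace equation in $\rr^N$, \emph{Adv. Math.} 291 (2016), 12--23.
\bibitem{Str} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Math. Z.} 187 (1984), 511--517.
\bibitem{Vaz} J. L. V\'azquez, \emph{Smoothing and decay estimates for nonlinear diffusion equations}, Oxford University Press, 2006.
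\bibitem{Vet} J. V\'etois, A priori estimates and application to the symmetry of solutions for critical $p$-Laplace equations, \emph{J. Differential Equations} 260 (2016), 149--161.
\bibitem{Ye} R. Ye, Global existence and convergence of Yamabe flow, \emph{J. Differential Geom.} 39 (1994), 35--50.
\end{thebibliography}

\end{document}
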